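\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage[margin=1.4in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Tverberg--Vre\'cica conjecture in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
  We prove that any two sets of $3r-2$ and $3s-2$ points in $\R^3$ can be split into $r$ and $s$ classes, respectively, so that one line meets the convex hulls of all $r+s$ classes. The analogous statement holds for $d-1$ sets and a $(d-2)$-flat in $\R^d$. This settles the case of codimension two of a 1993 conjecture of Tverberg and Vre\'cica.
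\end{abstract}

\section{Introduction}

Say that a flat in $\R^d$ {\em stabs} a partition of a finite point set if it meets the convex hull of each class. This note is devoted to the following result:

\begin{theorem}\label{thm:main}
  Let $d \ge 2$ and let $r_0, \dots, r_{d-2}$ be positive integers. For $0 \le i \le d-2$, let $S_i$ be a set of $3r_i-2$ points in $\R^d$. Then there is a $(d-2)$-dimensional flat that, for every $i$, stabs some partition of $S_i$ into $r_i$ classes.
\end{theorem}

\noindent
Points may be repeated, and no general position is assumed. Nothing is required of the integers $r_i$, and none of the numbers $3r_i-2$ can be lowered (see Section~\ref{s:remarks}).

\bigskip

Projecting along a candidate flat turns each $S_i$ into a list of complex numbers, and the flat into the origin. We study the lists for which the origin {\em fails} to be a Tverberg point. They are of two kinds, shallow and deep, and each kind comes with a natural point of the unit circle. The heart of the proof is Lemma~\ref{lem:paths}, which builds a path between these two points near the common boundary of the two kinds. It follows that being a Tverberg point in the plane is expressed by a single continuous equation that is homogeneous under rotations (Lemma~\ref{lem:equation}). A Borsuk--Ulam theorem then solves these equations for all the $S_i$ at once.

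\subsection{Context and motivation}

By Tverberg's theorem~\cite{tverberg}, any $(r-1)(d+1)+1$ points in $\R^d$ can be split into $r$ classes whose convex hulls share a point, called a {\em Tverberg point}. The planar case is due to Birch~\cite{birch}. In 1993, Tverberg and Vre\'cica~\cite{tv} proposed an extension to flats of any dimension:

\begin{conjecture}[Tverberg--Vre\'cica]\label{conj:tv}
  Let $0 \le k \le d-1$. For $0 \le i \le k$, let $r_i$ be a positive integer and let $S_i$ be a set of $(r_i-1)(d-k+1)+1$ points in $\R^d$. Then there is a $k$-dimensional flat that, for every $i$, stabs some partition of $S_i$ into $r_i$ classes.
\end{conjecture}

\noindent
The conjecture contains Tverberg's theorem ($k=0$). It also implies the center transversal theorem of Dol'nikov~\cite{dolnikov} and of \v{Z}ivaljevi\'c and Vre\'cica~\cite{zv}, and with it the ham sandwich theorem. The survey of B\'ar\'any and Sober\'on~\cite{survey} gives more background.

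\bigskip

Tverberg and Vre\'cica verified the case $k=d-1$. For $k=d-2$ they proved a weaker statement, with $3r_i$ points in place of $3r_i-2$. Subsequent progress used equivariant topology and imposed arithmetic conditions. \v{Z}ivaljevi\'c~\cite{zivaljevic} treated the case where $d$ and $k$ are odd and all $r_i$ equal the same odd prime, and Vre\'cica~\cite{vrecica} the case where all $r_i$ equal~$2$. The most general result that we know of is due to Karasev~\cite{karasev}: the conjecture holds if all $r_i$ are powers of one prime $p$ and $p(d-k)$ is even. Colorful and complex versions, again under primality assumptions, were obtained by Blagojevi\'c, Matschke and Ziegler~\cite{bmz} and by Sadovek and Sober\'on~\cite{ss}.

These results leave out, for instance, lines in $\R^3$ with $(r_0,r_1)=(3,5)$ or $(6,6)$. Theorem~\ref{thm:main} is the full case $k=d-2$ of Conjecture~\ref{conj:tv}. In particular, the conjecture holds for all parameters when $d \le 3$. We do not settle the range $1 \le k \le d-3$.

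\bigskip

Our argument has some resemblance to the proof by Cheong, Goaoc and Holmsen~\cite{cgh-note,cgh} that the components of the space of line transversals to disjoint open convex sets in $\R^3$ are acyclic. They project to the plane and work with the directions that are {\em not} transversal. At a boundary direction they extract a few tight halfplanes, and an ordering argument turns these into an explicit arc leading to a set that is well understood. We do not use their theorem. In our setting the order is the cyclic order of the projected points. It shows that a single halfplane is responsible for leaving the deep set, and it prescribes the arcs to follow from the normal of that halfplane.

Two ingredients are not new. Lemmas~\ref{lem:birch} and~\ref{lem:deep} are essentially Birch's~\cite{birch}. The fact that shallow halfplanes point in a common direction (Lemmas~\ref{lem:three} and~\ref{lem:nu}) is the principle behind the centerpoint and center transversal theorems. We include proofs, since we need these statements for degenerate configurations too.

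\section{Background}
\label{s:background}

We identify the plane with $\C$, write $\s^1$ for its unit circle, and put $\langle u,w\rangle = \operatorname{Re}(\bar u w)$. For $u \in \s^1$, let $H_u$ be the closed halfplane $\{w : \langle u,w\rangle \ge 0\}$. A {\em list} is a vector $z=(z_1,\dots,z_n) \in \C^n$, and its entries are always counted with multiplicity. For an integer $q \ge 1$ we set
\[ N_q(z) = \{u \in \s^1 : H_u \text{ contains at most $q-1$ entries of $z$}\}. \]
The list $z$ is {\em $q$-deep} if $N_q(z)$ is empty. It is {\em $q$-divisible} if its entries can be split into $q$ classes, each having $0$ in its convex hull. Each such class has an entry in every $H_u$, so a $q$-divisible list is $q$-deep.

\begin{lemma}\label{lem:three}
  If $z$ has more than $3(q-1)$ entries, then $0 \notin \conv N_q(z)$.
\end{lemma}
\begin{proof}
  Otherwise, by Carath\'eodory's theorem, $0$ is a convex combination of three elements $u_1,u_2,u_3$ of $N_q(z)$, not necessarily distinct. The halfplanes $H_{u_1}, H_{u_2}, H_{u_3}$ then cover $\C$, but together they contain at most $3(q-1)$ entries.
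\end{proof}

\bigskip

Suppose that $z \in \C^n$ has no zero entry. Sorting all the real arguments of its entries gives a nondecreasing sequence $(\theta_j)_{j \in \Z}$ with $\theta_{j+n}=\theta_j+2\pi$, in which any $n$ consecutive terms represent each entry once. We call it the {\em angle sequence} of $z$. It is unique up to a shift of the index. Near any given list it can be chosen to depend continuously on $z$: cut the plane along a ray that avoids the entries, and sort the arguments.

The number of entries in $H_{e^{it}}$ is the number of indices $l$ with $|\theta_l - t| \le \pi/2$. This number is at most $q-1$ if and only if $[t-\frac\pi2,t+\frac\pi2] \subset (\theta_j,\theta_{j+q})$ for some $j$. Hence
\begin{equation}\label{eq:N}
  N_q(z) = \bigcup_{j \in \Z} \left\{ e^{it} : \theta_j+\tfrac{\pi}{2} < t < \theta_{j+q}-\tfrac{\pi}{2} \right\}.
\end{equation}
In particular, $z$ is $q$-deep if and only if $\theta_{j+q}-\theta_j \le \pi$ for all $j$.

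\begin{lemma}[Birch]\label{lem:birch}
  A $q$-deep list with $3q$ entries is $q$-divisible.
\end{lemma}
\begin{proof}
  We use induction on the number of zero entries. If there is none, consider for $1 \le j \le q$ the three entries with angles $\theta_j$, $\theta_{j+q}$, $\theta_{j+2q}$. Their directions cut the circle into three arcs of length at most $\pi$, so their convex hull contains $0$. These $q$ triples form the required partition.

  Now suppose that $z_1=0$, and let $z'=(z_2,\dots,z_{3q})$. Every $H_u$ contains at least $q-1$ entries of $z'$. By Lemma~\ref{lem:three} we have $0 \notin \conv N_q(z')$, so there is a unit vector $e$ with $\langle u,e\rangle \ge 0$ for all $u \in N_q(z')$. The list $(e,z_2,\dots,z_{3q})$ is therefore $q$-deep, and it is $q$-divisible by induction. The same partition works for $z$, because the class containing $z_1=0$ has $0$ in its convex hull.
\end{proof}

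\bigskip

The only topological tool we need is a theorem of Dold~\cite{dold} (see also~\cite[Section~6.2]{matousek}): if a nontrivial finite group acts freely on the spheres $\s^a$ and $\s^b$ and there is a continuous equivariant map $\s^a \to \s^b$, then $a \le b$. We use it in the following form.

\begin{lemma}\label{lem:BU}
  Let $\s^{2d+1}$ be the unit sphere of $\C^{d+1}$, and let $m_0,\dots,m_{d-1}$ be positive integers. Let $f_0,\dots,f_{d-1} : \s^{2d+1} \to \C$ be continuous functions with $f_i(\lambda \xi)=\lambda^{m_i}f_i(\xi)$ for all $\lambda \in \s^1$ and $\xi \in \s^{2d+1}$. Then the $f_i$ have a common zero.
\end{lemma}
\begin{proof}
  Take a prime $p$ larger than every $m_i$. The group of $p$th roots of unity acts freely on $\s^{2d+1}$ by scalar multiplication. It also acts freely on the unit sphere $\s^{2d-1}$ of $\C^d$, with $\lambda$ multiplying the $i$th coordinate by $\lambda^{m_i}$. If $f=(f_0,\dots,f_{d-1})$ had no zero, then $f/\|f\|$ would be an equivariant map $\s^{2d+1} \to \s^{2d-1}$.
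\end{proof}

\section{Building paths between directions}
\label{s:paths}

Throughout this section we fix $r \ge 2$ and put $n=3r-2$. Note that $2r \le n$. Let $\Sigma \subset \C^n$ be the set of $r$-divisible lists and let $D \subset \C^n$ be the set of $r$-deep lists. Both sets are closed and invariant under the rotations $z \mapsto \lambda z$, $\lambda \in \s^1$, and we have $0 \in \Sigma \subseteq D$. We call the lists outside $D$ {\em shallow}.

We want to assign a point of $\s^1$ to every list outside $\Sigma$. We first do so separately for shallow and for deep lists.

\begin{lemma}\label{lem:nu}
  There is a continuous map $\nu : \C^n \setminus D \to \s^1$ such that $\nu(\lambda z)=\lambda\nu(z)$ for all $\lambda \in \s^1$, and such that $\nu(z)$ is a positive multiple of a point of $\conv N_r(z)$.
\end{lemma}
\begin{proof}
  Let $\rho(z,u)$ be the $r$th largest of the numbers $\langle u,z_1\rangle, \dots, \langle u,z_n\rangle$, and let $\omega(z,u)=\max\{0,-\rho(z,u)\}$. The function $\omega$ is continuous, it satisfies $\omega(\lambda z,\lambda u)=\omega(z,u)$, and it is positive exactly when $u \in N_r(z)$. Put
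  \[ V(z)=\int_{\s^1} \omega(z,u)\, u \; du, \]
  where $du$ is arc length. If $z$ is shallow, then $V(z)$ is a positive multiple of the barycenter of a probability measure on $N_r(z)$. This barycenter lies in $\conv N_r(z)$, so it is nonzero by Lemma~\ref{lem:three}. We take $\nu=V/|V|$.
\end{proof}

Call two nonzero entries {\em opposite} if one is a negative multiple of the other.

\begin{lemma}\label{lem:deep}
  A list $z \in D \setminus \Sigma$ has no zero entry, and it does not contain two disjoint pairs of opposite entries.
\end{lemma}
\begin{proof}
  Suppose that $z \in D$ has a zero entry. The other $3(r-1)$ entries form an $(r-1)$-deep list, which is $(r-1)$-divisible by Lemma~\ref{lem:birch}. Taking the zero entry as one more class shows that $z \in \Sigma$.

  Suppose next that $z \in D$ contains two disjoint pairs of opposite entries. Each pair has $0$ in its convex hull, so $z \in \Sigma$ if $r=2$. If $r \ge 3$, let $z'$ be the list of the other $3(r-2)$ entries. For all but finitely many $u$, the halfplane $H_u$ contains exactly one entry of each pair, and hence at least $r-2$ entries of $z'$. Since $N_{r-2}(z')$ is open, it must be empty. By Lemma~\ref{lem:birch} the list $z'$ is $(r-2)$-divisible, and again $z \in \Sigma$.
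\end{proof}

For a list with no zero entry, and in particular for a list in $D \setminus \Sigma$, we define
\[ P(z)=\prod_{l=1}^n \frac{z_l}{|z_l|} \in \s^1. \]
Rotating $z$ by $\lambda$ multiplies both $P(z)$ and $\nu(z)^n$ by $\lambda^n$. The next lemma is the main step of the proof. For every shallow list $z$ close to $D \setminus \Sigma$, it provides a path $s \mapsto \nu(z)^n e^{is\Lambda(z)}$, $s \in [0,1]$, that leads from $\nu(z)^n$ to $P(z)$, has bounded length, and varies continuously with $z$.

\begin{lemma}\label{lem:paths}
  There are an open rotation-invariant set $O$ of lists without zero entries, with $D \setminus \Sigma \subseteq O \subseteq \C^n \setminus \Sigma$, and a continuous rotation-invariant function $\Lambda : O \setminus D \to [-2\pi n, 2\pi n]$ such that
  \[ \nu(z)^n \, e^{i\Lambda(z)} = P(z) \qquad \text{for all } z \in O \setminus D. \]
\end{lemma}
\begin{proof}
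  For a list with no zero entry, call an index $j$ of its angle sequence {\em wide} if $\theta_{j+r}-\theta_j>\pi$. This depends only on $j$ modulo $n$. Consider the set of lists outside $\Sigma$ that have no zero entry and at most one wide index modulo $n$, and let $O$ be its interior. It is rotation-invariant.

  \medskip

  We first show that every $z^* \in D \setminus \Sigma$ lies in $O$. By Lemma~\ref{lem:deep}, and since $\Sigma$ is closed, the lists near $z^*$ have no zero entry and lie outside $\Sigma$. Choose their angle sequences continuously. It suffices to check, for each of the finitely many pairs of distinct residues $j,l$ modulo $n$, that $j$ and $l$ are not both wide for any list close enough to $z^*$. There are two cases.

  Suppose that $l \equiv j \pm r$, say $l \equiv j+r$. If $j$ and $j+r$ were both wide, we would have $\theta_{j+2r}-\theta_j>2\pi$. But $2r \le n$, so $\theta_{j+2r} \le \theta_{j+n}=\theta_j+2\pi$. Thus $j$ and $l$ are never both wide.

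  Otherwise the four indices $j$, $j+r$, $l$, $l+r$ are distinct modulo $n$, so they represent four different entries. As $z^*$ is $r$-deep, both $\theta_{j+r}-\theta_j$ and $\theta_{l+r}-\theta_l$ are at most $\pi$ at $z^*$. They cannot both equal $\pi$, since $z^*$ would then contain two disjoint pairs of opposite entries, contrary to Lemma~\ref{lem:deep}. So one of them is less than $\pi$ at $z^*$, and it remains so nearby. This proves that $D \setminus \Sigma \subseteq O$.

  \medskip

  Now let $z \in O \setminus D$. It has exactly one wide index $j$ modulo $n$. By Equation~\eqref{eq:N}, the set $N_r(z)$ is the single open arc of directions $e^{it}$ with
  \begin{equation}\label{eq:arc}
    \theta_j+\tfrac{\pi}{2} < t < \theta_{j+r}-\tfrac{\pi}{2}.
  \end{equation}
  This arc has length at most $\pi$, so the positive multiples of its points form a convex set. By Lemma~\ref{lem:nu}, it follows that $\nu(z)=e^{it}$ for a unique $t$ satisfying~\eqref{eq:arc}. We let $n$ copies of this direction travel along the circle, one from the angle $t$ to each of the angles $\theta_{j+1},\dots,\theta_{j+n}$, and we add up their signed displacements:
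  \[ \Lambda(z)=\sum_{l=j+1}^{j+n} (\theta_l-t). \]

  Replacing $j$ by $j+n$ adds $2\pi$ to $t$ and to each $\theta_l$ in the sum, and shifting the index of the angle sequence changes nothing. So $\Lambda(z)$ is well defined. A rotation of $z$ adds the same constant to $t$ and to each $\theta_l$, so $\Lambda$ is rotation-invariant. All the angles in the sum lie in $[\theta_j,\theta_j+2\pi]$, which gives $|\Lambda(z)| \le 2\pi n$. Moreover, $e^{i\Lambda(z)}=P(z)\,\nu(z)^{-n}$.

  It remains to check continuity. Choose the angle sequences continuously near $z$. The index $j$ stays wide, and it is the only wide index modulo $n$ as long as we remain in $O$. The number $t$ is the argument of $\nu$ in the open interval~\eqref{eq:arc}, whose endpoints move continuously and whose length is at most $\pi$. Hence $t$ varies continuously, and so does $\Lambda$.
\end{proof}

\section{Wrapping up}

The paths of Lemma~\ref{lem:paths} allow us to glue $\nu^n$ to $P$. The outcome is an equation for the set of divisible lists.

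\begin{lemma}\label{lem:equation}
  Let $r \ge 1$ and $n=3r-2$. There is a continuous function $\Psi_r : \C^n \to \C$ such that
  \begin{itemize}
    \item $\Psi_r(\lambda z)=\lambda^n \Psi_r(z)$ for all $\lambda \in \s^1$ and $z \in \C^n$, and
    \item $\Psi_r(z)=0$ if and only if $z$ is $r$-divisible.
  \end{itemize}
\end{lemma}
\begin{proof}
  For $r=1$ take $\Psi_1(z)=z_1$. Let $r \ge 2$, and keep the notation of Section~\ref{s:paths}. For $z \notin \Sigma$ put
  \[ \chi(z)=\frac{\dist(z,\C^n \setminus O)}{\dist(z,\C^n \setminus O)+\dist(z,D)}. \]
  The nonempty closed sets $\C^n \setminus O$ and $D$ meet only in $\Sigma$, so the denominator is positive. The function $\chi$ is continuous and rotation-invariant. It equals $1$ on $D \setminus \Sigma$ and vanishes outside $O$. Define $\Phi : \C^n \setminus \Sigma \to \s^1$ by
  \[ \Phi(z)=\begin{cases}
       P(z) & \text{if } z \in D \setminus \Sigma,\\
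       \nu(z)^n \, e^{i\chi(z)\Lambda(z)} & \text{if } z \in O \setminus D,\\
       \nu(z)^n & \text{if } z \notin O \cup D.
     \end{cases} \]
  In each case $\Phi(\lambda z)=\lambda^n\Phi(z)$.

  We check continuity on the two open sets $\C^n \setminus D$ and $O$, which cover $\C^n \setminus \Sigma$. On $\C^n \setminus D$ we have $\Phi=\nu^n e^{i\alpha}$, where $\alpha=\chi\Lambda$ on $O \setminus D$ and $\alpha=0$ elsewhere. The function $\alpha$ is continuous because $\Lambda$ is bounded and $\chi$ vanishes outside $O$. On $O$, Lemma~\ref{lem:paths} gives $\Phi=Pe^{i\beta}$, where $\beta=(\chi-1)\Lambda$ on $O \setminus D$ and $\beta=0$ on $O \cap D$. The function $\beta$ is continuous because $\Lambda$ is bounded and $\chi=1$ on $O \cap D$.

  Finally, set $\Psi_r(z)=\dist(z,\Sigma)\,\Phi(z)$ for $z \notin \Sigma$, and $\Psi_r(z)=0$ for $z \in \Sigma$. Since $|\Phi|=1$ and $\Sigma$ is closed and rotation-invariant, $\Psi_r$ has the required properties.
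\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Write the points of $\s^{2d+1} \subset \C^d \times \C$ as $\xi=(a,c)$, and associate with $\xi$ the affine map
  \[ \varphi_\xi : \R^d \to \C, \qquad \varphi_\xi(p)=a_1p_1+\dots+a_dp_d-c. \]
  Enumerate each $S_i$ in some order, and let $\varphi_\xi(S_i) \in \C^{3r_i-2}$ be the list of the images of its points. Define
  \[ f_i(\xi)=\Psi_{r_i}\bigl(\varphi_\xi(S_i)\bigr) \quad (0 \le i \le d-2), \qquad f_{d-1}(\xi)=a_1^2+\dots+a_d^2. \]
  Since $\varphi_{\lambda\xi}=\lambda\varphi_\xi$, these $d$ functions satisfy the hypothesis of Lemma~\ref{lem:BU}, with $m_i=3r_i-2$ for $i \le d-2$ and $m_{d-1}=2$. Let $\xi=(a,c)$ be a common zero. By Lemma~\ref{lem:equation}, the list $\varphi_\xi(S_i)$ is $r_i$-divisible for every $i$.

  \bigskip

  We have $a \neq 0$, for otherwise every entry of $\varphi_\xi(S_0)$ would equal $-c \neq 0$ and this list would not be $r_0$-divisible. Write $a=x+iy$ with $x,y \in \R^d$. The equation $f_{d-1}(\xi)=0$ says that $\|x\|=\|y\|$ and $x \cdot y=0$. Hence $x$ and $y$ are linearly independent, the map $\varphi_\xi$ is onto, and $L=\varphi_\xi^{-1}(0)$ is a flat of dimension $d-2$.

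  Each $S_i$ has a partition into $r_i$ classes such that every class $A$ satisfies $0 \in \conv \varphi_\xi(A)=\varphi_\xi(\conv A)$. This means that $L$ meets $\conv A$, so $L$ stabs the partition.
\end{proof}

\section{Concluding remarks}
\label{s:remarks}

Let us check that the numbers in Theorem~\ref{thm:main} are the best possible. By symmetry it is enough to consider $S_0$, and we may assume that $r_0 \ge 2$. Tverberg's theorem is sharp, so a plane $\Pi \subseteq \R^d$ contains a set $S_0$ of $3r_0-3$ points with no partition into $r_0$ classes whose convex hulls share a point. Choose points $q_1,\dots,q_{d-2}$ that together with $\Pi$ affinely span $\R^d$, and let $S_i$ consist of $3r_i-2$ copies of $q_i$. A $(d-2)$-flat through all the $q_i$ meets $\Pi$ in at most one point, so it stabs no partition of $S_0$ into $r_0$ classes.

\bigskip

The same proof applies to complex hyperplanes. Given $d$ sets of $3r_i-2$ points in $\C^d$, define $\varphi_\xi : \C^d \to \C$ by the same formula, and use the last set in place of the equation $a_1^2+\dots+a_d^2=0$. We obtain a complex affine hyperplane that, for every $i$, stabs a partition of the $i$th set into $r_i$ classes. Thus, for hyperplanes, the complex Tverberg--Vre\'cica theorem of~\cite{ss} needs no condition on the $r_i$.

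\bigskip

The exponent $n$ in Lemma~\ref{lem:equation} has a geometric reason. Our function $\Psi_r$ is symmetric in its $n$ variables. Suppose that $r \ge 3$ is odd, so that $n$ is odd, and let $z$ be the list of the $n$th roots of unity. No two entries are opposite, so a class with $0$ in its convex hull needs three entries, and $z$ is not $r$-divisible. The rotation by $2\pi/n$ only permutes the entries of $z$. Hence a symmetric function that vanishes only on $\Sigma$ can satisfy $\Psi(\lambda z)=\lambda^m\Psi(z)$ only if $n$ divides $m$.

\bigskip

Our argument is planar in two ways. It relies on the cyclic order of the entries, and it relies on Lemma~\ref{lem:deep}, which implies that the corners of a depth region are Tverberg points. The latter property fails in $\R^3$, as shown by Avis~\cite{avis}. Flats of codimension three and higher therefore seem to call for a different idea.

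\end{document}
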